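# Nearly Optimal Fair Coin Flipping Without Key Agreement: An Oracle Separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two-party coin flipping with $r$ messages is considered, where the honest party must output a bit even if the other party stops. One-way functions give bias $O(1/\sqrt r)$, and oblivious transfer gives the optimal bias $O(1/r)$. Whether improving on $1/\sqrt r$ requires public-key cryptography has been an open question, with a positive answer known for constant $r$. The answer for polynomial $r$ is shown to be negative, as far as relativizing reductions are concerned. Relative to an oracle, there is a protocol with bias $r^{-1+o(1)}$ against malicious parties, and there is no key agreement, even infinitely often. The construction rests on the threshold for key agreement from erasure sources, by which a weak secret correlation is made useless by an equally rare leak. A rewinding argument lets the eavesdropper use the same leak in every round.

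## I. Introduction

In the fair coin flipping problem, Alice and Bob exchange $r$ messages in order to output a common uniform bit. One of them may be corrupt, and may send arbitrary messages or stop at any time. The honest party must nevertheless output a bit $W\in\{\pm1\}$. The corrupt party achieves the *bias*

$$\big|\mathbb P[W=1]-\tfrac12\big|=\tfrac12\big|\mathbb E[W]\big|.$$

Cleve [2] showed that some efficient party can always achieve bias $\Omega(1/r)$. One-way functions suffice to limit the bias to $O(1/\sqrt r)$ [2], [3]. Moran, Naor, and Segev [4] reached $O(1/r)$ by using oblivious transfer (OT), and asked which assumptions are needed.

We study the form of this question posed by Haitner, Makriyannis, and Omri [5]: does bias $o(1/\sqrt r)$ imply OT, or at least key agreement? They obtained infinitely-often key agreement when $r$ is constant. They left open both the case of growing $r$ and the implication to OT.

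### A. Overview of the Main Results

We show that neither implication has a relativizing proof when $r$ is polynomial in the security parameter, even if the bias is within a factor $r^{o(1)}$ of Cleve's bound.

The starting point is the analysis of erasure sources by Gohari, Günlü, and Kramer [1], which extends work of Maurer and Wolf [6]. Suppose that Eve sees the symbols of Alice and Bob with a small probability, and sees nothing otherwise. Then a cross ratio of the source decides whether a key can be generated. For bits with correlation $h$, a leak of probability about $2h$ already prevents it. A leak of probability $\lambda$, on the other hand, adds at most $\lambda$ to the bias of a coin. We therefore look for a fair protocol whose secret correlation is always of order $1/r$, and add a leak of that order.

The construction has three parts.

1. An oracle deals backup bits that are independent until a hidden random time and equal afterwards, as in [4]. It discloses this time after a short delay, so that the secret correlation stays below $r^{-1+o(1)}$.
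2. Longer oracle queries shorten the delay and receive more leaks. Every protocol thus faces an efficient eavesdropper who sees more than its parties do.
3. The leaks are drawn once per execution. Fresh leaks in every round would accumulate and ruin fairness, but they are what a direct attack on key agreement needs. We show that an eavesdropper, who works on a finished transcript, can simulate fresh leaks by rewinding. A corrupt party cannot do so, because it must decide before it receives the next message.

The third part is the main technical step. Its recursion is modeled on simulators for concurrent zero knowledge [7], [8]. Trading running time for early disclosure is the idea behind timed commitments [9].

Section II gives definitions and reviews earlier work. Section III describes the oracle and states the results, and Section IV contains the proofs.

## II. Preliminaries

### A. Notation and Definitions

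Logarithms have base two. We write $Y_{1:t}$ for $(Y_1,\dots,Y_t)$, and $\mathrm{tow}(\ell)$ for a tower of $\ell$ twos. Output bits take values in $\{\pm1\}$. The size of an oracle circuit counts wires, so it bounds the total length of the queries. Polynomial-time oracle machines obey their time bound for every oracle.

**Definition 1.** A polynomial-time protocol with common input $1^n$ and output bits $X_A,X_B$ is an *infinitely-often key agreement* if the following holds on some infinite set of values $n$. The probability $\mathbb P[X_A\ne X_B]$ is negligible, and every polynomial-time Eve who sees the transcript guesses $X_B$ with negligible advantage.

### B. Known Bounds on the Bias

Cleve and Impagliazzo [10] showed that an unbounded party who deviates only by stopping can achieve bias $\Omega(1/\sqrt r)$. After the partial results in [11], [12], Maji and Wang [13] proved the same bound for parties who make polynomially many queries to a random oracle. They later extended it to black-box uses of public-key encryption [14]. These results say which primitives do not suffice for small bias. The following result says what small bias implies, and it is the closest to our work.

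**Theorem 1** ([5]). *There is a constant $c>0$ such that, for every constant $r$, an $r$-round protocol with bias at most $c/\sqrt r$ implies infinitely-often key agreement.*

### C. Conditions That Exclude Key Agreement

**Theorem 2** ([1, Theorem 5], binary case). *Let Alice and Bob observe i.i.d. pairs of bits with probabilities $p_{ij}>0$. Let Eve observe each pair independently with probability $\lambda$, and an erasure otherwise. Put $\chi=p_{00}p_{11}/(p_{01}p_{10})$. The secret-key capacity is zero if and only if*

$$1-\lambda\le\min\{\chi,1/\chi\}^{1/2}.$$

For the zero-capacity direction, one splits the source into a large product part and a small remainder. Eve can simulate the label of the part from her rare observations; see the Doeblin condition in [1, Lemma 5]. We prove the sequential version of this argument that we need.

The one result that our proofs use without proof is the attack of Impagliazzo and Rudich [15], in the form given by Barak and Mahmoody.

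**Theorem 3** ([16]). *Let Alice and Bob be computationally unbounded, and let each make at most $m$ queries to a finite table of independent random entries with rational probabilities. For every $\delta>0$, some Eve who sees the transcript and makes $O(m^2/\delta^2)$ queries guesses $X_B$ with probability at least $\mathbb P[X_A=X_B]-\delta$.*

## III. Main Results

### A. The Separation

**Theorem 4.** *There is an oracle relative to which both of the following hold.*

*(i) There is a coin flipping protocol that, on input $1^r$, runs in polynomial time and sends $r+5$ messages. Two honest parties always agree. For all large $r$, every corrupt party given by an oracle circuit of size less than $2^{(\log r)^{4/3}}$ achieves bias at most*

$$\frac{2^{O((\log r)^{2/3})}}{r}.$$

*(ii) There is no infinitely-often key agreement.*

The size bound in (i) is superpolynomial. Hence (i) gives bias $r^{-1+o(1)}$ against all efficient parties whenever $r$ is polynomially related to the security parameter.

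Fully black-box reductions relativize [17], and both OT and public-key encryption imply key agreement by such reductions [18]. We obtain the following.

**Corollary 1.** *No relativizing reduction, and in particular no fully black-box reduction, constructs key agreement, public-key encryption, or OT from coin flipping with polynomially many messages and bias $r^{-1+\varepsilon}$, for any fixed $\varepsilon>0$.*

**Remark 1.** Corollary 1 shows that Theorem 1 has no relativizing extension to polynomial $r$. It does not exclude a non-relativizing proof. It also does not cover bias exactly $O(1/r)$, or a very slowly growing number of messages.

### B. The Oracle

For an integer $r$, let

$$K=\lceil(\log r)^{2/3}\rceil,\qquad h=\frac{2^K}{r},\qquad q=4^Kh=\frac{8^K}{r}.$$

We use only $r\ge r_0$, where the constant $r_0$ ensures that $q\le1/2$. Let $H_r:\{0,1\}^r\to\{0,1\}^{3r}$ be independent uniformly random functions, and write $H$ for the whole family.

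**Definition 2.** A *session* of size $r$ is a tuple $s=(s_0,\dots,s_{r+2})$ of $3r$-bit strings. Every session has the following independent data:

- a *switch time* $T$ with $\mathbb P[T=j]=h(1-h)^{j-1}$ for $j\ge1$;
- uniform bits $e_1,\dots,e_r$, which define the *backup bits* $d_t=e_{\min\{t,T\}}$;
- *flags* $F_1,\dots,F_{2^K}$, each equal to $1$ with probability $2q$ and to $0$ otherwise.

The *record* of the session is $\omega=(\min\{T,r+1\},d_{1:r})$.

**Definition 3.** A query to the *dealer* $D$ consists of a *level* $k\ge1$, a session $s$, and *tokens* $\tau_0,\dots,\tau_{r+2}$, some of which may be blank. A token $\tau_i$ is *valid* if $H(\tau_i)=s_i$. The dealer reports which tokens are valid, and then does the following.

1. If $k\ge K$, it returns $\omega$ and all flags.
2. If $k<K$ and one of $\tau_0,\tau_1$ is not valid, it returns nothing more.
3. Otherwise, let the *stage* $t$ be the largest $t\le r$ for which $\tau_0,\dots,\tau_t$ are valid. The dealer returns $F_1,\dots,F_{2^k}$. If one of these flags is $1$, or if $T\le t-(K-k)$, it also returns $\omega$. If not, it returns the bits $d_j$ for which $j\le t$ and $\tau_{j+2}$ is valid.

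**Definition 4.** A query $z$ to the oracle $\mathcal O$ encodes a deterministic oracle machine, its input, and padding. Let $k=\lfloor\sqrt{\log|z|}\rfloor$. The oracle runs the machine for at most $\mathrm{tow}(|z|)$ steps. The machine may query $H$, and $D$ at levels up to $k$, with total query length at most $2^{2^k}$. The oracle returns the machine's output bit, or $+1$ if a limit is violated.

For large $r$, queries to $H_r$ and level-one queries to $D$ can be answered through $\mathcal O$ in time polynomial in $r$.

### C. The Protocol

Alice owns the even indices in $\{0,\dots,r+2\}$, and Bob owns the odd ones.

1. Each party draws a uniform token $\tau_i\in\{0,1\}^r$ for every index it owns. Alice and then Bob send the values $s_i=H(\tau_i)$. This fixes a session $s$.
2. For $t=0,\dots,r+2$, the owner of $t$ sends $\tau_t$.
3. If all tokens arrive and are valid, both parties output $d_r$.

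Suppose that $\tau_t$ is the first token that is missing or invalid. The other party outputs $d_{t-1}$ if $2\le t\le r+1$. It can read this bit because it holds $\tau_0,\dots,\tau_{t-1}$ and its own token $\tau_{t+1}$. It outputs $d_{r-1}$ if $t=r+2$, and a fresh uniform bit if $t\le1$ or if Step 1 fails.

**Theorem 5.** *With probability one over $\mathcal O$, the following holds for all large $r$. No corrupt party of size less than $2^{K^2}$ achieves bias larger than $2\cdot16^K/r$.*

**Theorem 6.** *For every polynomial-time oracle protocol with output bits $X_A,X_B$, there is a polynomial-time Eve whose guess $X_E$ satisfies*

$$\mathbb P[X_E=X_B]\ge\mathbb P[X_A=X_B]-2n^{-4}$$

*for all large $n$. Both probabilities are over $\mathcal O$ and the coins of the parties.*

### D. A Two-Bit Example

Let Alice and Bob run many sessions, and stop each one after $\tau_0$ and $\tau_1$. Bob can read $d_1$ and Alice can read $d_2$. These are uniform bits with correlation $\mathbb P[T=1]=h$. An Eve below level $K$ who holds only the public tokens sees them exactly when one of her flags is $1$. They thus form an erasure source, and Theorem 2 gives zero capacity if and only if

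$$\lambda\ge\frac{2h}{1+h}.$$

So the flags cannot be omitted, and their probability is the smallest possible up to a factor $r^{o(1)}$. The parties may discard the sessions whose flags they see, but a longer query gives Eve further flags. Theorem 6 covers all other uses of the dealer, including those in which sessions and tokens are themselves kept secret.

## IV. Proofs

### A. Proof of Theorem 4

Part (i) holds with probability one by Theorem 5. We show that part (ii) does too.

Given a protocol $\Pi$, define $\Pi'$ as follows. Alice first simulates $n^4$ executions of $\Pi$ by herself. If any of them ends in disagreement, she says so and both parties output $+1$. Otherwise, they run $\Pi$.

If $\Pi$ has disagreement probability $x$ relative to a fixed oracle, then $\Pi'$ has disagreement probability $x(1-x)^{n^4}\le n^{-4}$. The Eve of Theorem 6 for $\Pi'$ therefore errs with average probability at most $3n^{-4}$. By Markov's inequality, the oracles for which she errs with probability above $1/n$ have measure at most $3n^{-3}$. By the Borel–Cantelli lemma, for almost every oracle she errs with probability at most $1/n$ for all large $n$.

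Fix such an oracle. Whenever $x\le n^{-5}$, Alice's test passes with probability at least $1-1/n$, independently of the run of $\Pi$ that follows. Eve then guesses the key of $\Pi$ with probability at least $1-2/n$. Hence $\Pi$ is not an infinitely-often key agreement. There are only countably many protocols, which proves (ii). ∎

### B. Proof of Theorem 5

A circuit of size less than $2^{K^2}$ reaches only levels below $K$. For large $r$, the queries to $H$ and $D$ that it causes have total length at most $2^{K^2}2^{2^K}\le2^{r/16}$. We first bound its bias on average over the oracle.

**Lemma 1.** *Condition on any values of at most $2^{r/4}$ entries of $H$, and on the data of at most $2^{r/4}$ sessions. For large $r$, the honest output satisfies $|\mathbb E[W]|\le3\cdot16^K/r$.*

*Proof.* We may assume that the corrupt party queries $H$ on each token before it sends the token or presents it to $D$.

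Consider a modified experiment. The honest values $s_i$ are uniform strings. Each honest token is drawn only when it is sent, and $H$ is then set to $s_i$ at that point. The dealer accepts no token for an honest position that has not been sent, and the session $s$ receives fresh data.

The two experiments can be coupled to agree unless one of the following occurs:

- an unsent honest token equals a fixed point, a queried point, or another honest token;
- an honest $s_i$ equals the value of $H$ at another such point;
- $s$ is one of the fixed sessions.

These events have total probability $O(r2^{r/4}2^{-r})\le2^{-r/2}$. One of $\tau_0,\tau_1$ is honest, so the dealer discloses no data of $s$ before $s$ is fixed. We now work in the modified experiment.

Let $t\le r$, and suppose that the corrupt party is deciding whether to send $\tau_t$. It lacks $\tau_{t+1}$, so its stage is at most $t$. If all flags are $0$ and $t\le T$, the record is not disclosed. The party can then see only the bits $e_j$ with $j\le t$ and $j\ne t-1$.

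Define the *blind run* by answering the party's queries on $s$ as if all flags were $0$ and $T=\infty$. Let $\theta$ be the first index at which it fails to deliver a valid token in that run. We set $\theta=0$ if Step 1 fails, and $\theta=\infty$ if there is no failure. Then $\theta$ is independent of $T$ and of the flags. For $t\le r$, the event $\{\theta=t\}$ is independent of $e_{t-1}$, and of each $e_j$ with $j>t$. Here $e_{-1}$ and $e_0$ denote the fresh bits that are output after an early failure.

Suppose that all flags are $0$ and $T=j\le r-1$. The actual and blind runs agree on all decisions up to index $j$. Hence $W=e_{\theta-1}$ if $\theta\le j$, and $W=e_j$ otherwise. The conditional mean of $W$ is

$$\sum_{t\le j}\mathbb E\big[e_{t-1}\mathbb 1\{\theta=t\}\big]+\mathbb E\big[e_j\mathbb 1\{\theta>j\}\big]=-\mathbb E\big[e_j\mathbb 1\{\theta=j\}\big].$$

Its absolute value is at most $\mathbb P[\theta=j]$. Since $\mathbb P[T=j]\le h$ for all $j$, we obtain

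$$|\mathbb E[W]|\le h+2^K\cdot2q+(1-h)^{r-1}+2\cdot2^{-r/2}\le\frac{3\cdot16^K}{r}.\qquad∎$$

To pass to a fixed oracle, run $N=\lceil2^{r/8}\rceil$ executions with the same circuit and the same oracle. After each one, reveal the entries of $H$ and the sessions that it touched. Lemma 1 bounds the conditional mean of every output given the past. By Azuma's inequality, the average of the $N$ outputs exceeds $(3\cdot16^K+1)/r$ in absolute value with probability at most $2e^{-N/(2r^2)}$.

Given the oracle, the outputs are i.i.d., and their average is within $1/r$ of their mean with probability at least $1/2$. It follows that

$$\mathbb P\Big[\,\big|\mathbb E[W\mid\mathcal O]\big|>\frac{3\cdot16^K+2}{r}\Big]\le4e^{-N/(2r^2)}.$$

There are $2^{O(K^22^{K^2})}$ circuits to consider. A union bound and the Borel–Cantelli lemma complete the proof. ∎

### C. Proof of Theorem 6

Let the protocol run in time $n^c$, where $c$ is a positive integer, and put $k=\lceil\sqrt{c\log n}\,\rceil$. Note that $2^k/\log n\to\infty$. The protocol reaches only levels up to $k$, and its queries to $H$ and $D$ have total length at most

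$$m=n^c\,2^{2^k}.$$

A level-$k$ answer determines the answers at lower levels, so we assume that all its dealer queries have level $k$. Eve will work at level $6k$.

Call a session *small* if $K\le6k$, and *large* otherwise. Eve can read the data of a small session without tokens. In a large session, call the flags $F_j$ with $2^k<j\le2^{6k}$ *spare*. They are independent of the execution of the protocol.

Large sessions have $r>2^k$, and $H_r$ fails to be injective with probability at most $2^{-r}$. Except with probability $2^{-2^k}$, each position of each large session therefore has at most one valid token. Call this event $\mathcal I$.

We first implement the level-$k$ dealer by a table of independent entries, so that Theorem 3 applies. We then show how Eve simulates access to this table.

#### 1) Splitting the backup bits

Fix a large session and let $\Delta=K-k$. For $1\le t\le r$, define

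$$Y_t=\begin{cases}d_t,&T>t-\Delta,\\ \omega,&T\le t-\Delta.\end{cases}$$

So $Y_t$ is either a bit or the record, and $Y_1$ is a uniform bit. If the first $2^k$ flags are $0$, a level-$k$ query at stage $t$ discloses the record exactly when $Y_t$ is the record.

**Lemma 2.** *For $2\le t\le r$, $x\in\{\pm1\}^{t-1}$, and $b\in\{\pm1\}$, we have*

$$\mathbb P[Y_t=b\mid Y_{1:t-1}=x]\ge\frac{1-q}{2}.$$

*Proof.* The condition says that $d_{1:t-1}=x$ and $T\ge t-\Delta$. We have

$$\mathbb P[T>t,\ d_{1:t-1}=x]=(1-h)^t2^{-(t-1)},$$

and for $1\le j\le t$ we have

$$\mathbb P[T=j,\ d_{1:t-1}=x]\le h(1-h)^{j-1}2^{-(j-1)}.$$

As $h\le1/2$, the second probability is at most $2h\,4^{t-j}$ times the first. Summing over $t-\Delta\le j\le t$ gives a factor of at most $h4^{\Delta+1}\le q$. So $T>t$ has conditional probability at least $1-q$, and in that case $Y_t=e_t$ is a fresh uniform bit. ∎

By Lemma 2, there are probability distributions $\rho_t(\cdot\mid x)$ such that

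$$\mathbb P[Y_t=y\mid Y_{1:t-1}=x]=(1-q)\,\tfrac12\mathbb 1\{y\in\{\pm1\}\}+q\,\rho_t(y\mid x).\tag{1}$$

We introduce a label $A_t$ that equals $1$ when the second term is used. This is the splitting construction for Markov chains [19].

#### 2) Implementing the dealer by a table

The table contains the entries of $H$ and, for each small session, one entry with its record and flags. For each large session $s$, and for *all* strings $\tau_i$ whether valid or not, it contains the following independent entries.

- A *header* at address $(s,\tau_0,\tau_1)$. It holds $2^k$ flags and a record, distributed as in Definition 2.
- An *open entry* at address $(s,\tau_0,\dots,\tau_t)$, for $1\le t\le r$. It holds a label $A_{t+1}$ and a uniform bit $u_t$. If $t\ge2$, it also holds one sample from $\rho_t(\cdot\mid x)$ for every $x$.
- A *closed entry* at address $(s,\tau_0,\dots,\tau_t,\tau_{t+2})$, for $1\le t\le r$. It holds a uniform bit $v_t$.

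Addresses are tagged by their type. We set $A_1=A_{r+1}=0$, and every other label equals $1$ with probability $q$. We keep only the finitely many sessions and points of $H$ that fit into a query of length $m$.

The entries addressed by valid tokens define a sequence $Y_1,Y_2,\dots$ as follows. If $Y_{t-1}$ is a record, then $Y_t=Y_{t-1}$. Otherwise,

$$Y_t=\begin{cases}\text{the sample stored for }x=Y_{1:t-1},&A_t=1,\\ u_t,&A_t=0,\ A_{t+1}=1,\\ v_t,&A_t=A_{t+1}=0.\end{cases}\tag{2}$$

By (1), this sequence has the law of the sequence in Step 1. If some position has no valid token, we imagine an inaccessible one, so that the whole sequence is defined.

A party at stage $t$ can compute the dealer's answer from the table. It reads the header, and if a flag there is $1$, it uses the header's record. Otherwise, it reads the open entries up to $t$ and the closed entries up to $t-2$. These determine $Y_{1:t-2}$.

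If $A_t=1$, then (2) does not use $v_{t-1}$, so the party can compute $Y_{t-1}$ and $Y_t$. If $A_t=0$, then $Y_t$ is a record only when $Y_{t-1}$ is, and this can be decided without $v_{t-1}$. In both cases the party learns whether $Y_t$ is a record, and if so, which one. Any remaining bit $v_j$ is needed only when the party holds a valid $\tau_{j+2}$, and then it can read $v_j$.

On $\mathcal I$, this implementation has exactly the law of the level-$k$ dealer. Each party makes $O(m)$ table queries. Theorem 3 with $\delta=n^{-4}$ gives an attacker $\mathcal E$ who makes $O(m^2n^8)$ table queries.

#### 3) Simulating the table with fresh leaks

Return to the actual oracle and assume $\mathcal I$. We give $\mathcal E$ a table drawn from its conditional law given the dealer's level-$k$ answers to all possible queries. The table and the protocol execution then have the same joint law as in Step 2. We show that the table can be drawn lazily from two resources.

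The first is the *base oracle*. It supplies $H$, the data of small sessions, and the level-$k$ answers for large sessions. At stage $t$ it also supplies $\omega$ if $T\le t-\Delta+1$. It does not depend on the spare flags, and each of its answers can be computed from one query to $H$ or one level-$6k$ query to $D$.

The second is a *probe* $(s,t)$, which requires valid tokens $\tau_0,\dots,\tau_t$ with $t<r$. It returns $d_{1:t+1}$ with probability $2q$ and nothing otherwise, independently of everything else.

Entries with an invalid token are unused, so we draw them from their prior. If one of the first $2^k$ flags is $1$, the header holds the true flags and record, and all other entries of the session are drawn from their prior. Otherwise, the header holds zero flags and a fresh record, and the remaining entries have the following conditional law.

Given $Y_{1:r}$, the labels are independent, because (1) and (2) make the joint probability of labels and symbols a product over $t$. For $t<r$, we have $A_{t+1}=1$ with probability $q$ if $Y_t$ is a record, and with probability $1$ if $Y_{t+1}$ is the first record. If $Y_{t+1}$ is a bit, that probability is

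$$\pi_t=1-\frac{1-q}{2\,\mathbb P[Y_{t+1}\mid Y_{1:t}]}\le1-\frac{1-q}{1+q}\le2q,\tag{3}$$

where we used Lemma 2 for the opposite bit. Given the labels too, each component selected in (2) equals the corresponding $Y_t$, and all other components have their prior law.

To answer a query for an open or closed entry with index $t$, we first draw the header and the open entries $1,\dots,t$ in order, reusing those already drawn. For open entry $t$, we query the base oracle at stage $t$. If it discloses $\omega$, we know the whole sequence and sample directly.

Otherwise, and if $t<r$, we make the probe $(s,t)$. If it returns nothing, we set $A_{t+1}=0$. If it returns $d_{1:t+1}$, we set $A_{t+1}=1$ with probability $\pi_t/(2q)$, which is allowed by (3).

The open entry uses $Y_t$ only if $A_t=1$ or $A_{t+1}=1$. In either case, probe $t-1$ or probe $t$ has returned $Y_{1:t}$. A closed entry uses only $d_t$, and the tokens in its address let us read $d_t$ from the base oracle.

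We have obtained an algorithm $\mathcal A$ that simulates $\mathcal E$ exactly on $\mathcal I$. It halts if it ever sees two valid tokens for one position of a large session. Each *step* of $\mathcal A$ consists of local computation and at most one base query or probe. The probes of each session occur in the order $t=1,2,3,\dots$ without repetition. The number of steps is $O(m^3n^8)$, which for large $n$ is at most

$$M=2^L,\qquad L=2^{k+2}.$$

#### 4) Removing the fresh leaks

**Lemma 3.** *Fix the base oracle and the transcript, and let $L\ge10$. The output of $\mathcal A$ can be sampled within total variation distance $2^{-2L^2}$ without probes. The sampler uses at most $100L^5$ spare flags per session, and makes at most $2^{3L^2}$ queries to $H$ and to $D$ at level $6k$.*

Lemma 3 is proved in Section IV-D. For large $n$ we have $100L^5\le2^{6k}-2^k$, so there are enough spare flags. Each query has length $O(m)$, so the total query length is below $2^{2^{6k}}$. The resulting strategy guesses $X_B$ with probability at least

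$$\mathbb P[X_A=X_B]-n^{-4}-2\cdot2^{-2^k}-2^{-2L^2}\ \ge\ \mathbb P[X_A=X_B]-2n^{-4}.$$

The two terms $2^{-2^k}$ account for $\mathcal I$ in the agreement probability and in the guessing probability.

By averaging, some deterministic strategy within the same limits does as well. Only finitely many oracle entries matter, and all probabilities are rational. A machine can therefore find the best such strategy by exhaustive search and apply it to the transcript. This takes time at most a fixed number of exponentials in $\mathrm{tow}(n^c)$.

Eve submits this machine to $\mathcal O$ in one query of length $2^{36k^2}$. The query has level $6k$ and allows enough time. Its length is polynomial in $n$, because $k^2\le4c\log n$. ∎

### D. Proof of Lemma 3

A probe $(s,t)$ can be answered in two ways. If we know valid tokens up to $\tau_{t+3}$, we read $d_{1:t+1}$ from the dealer and toss a private coin with success probability $2q$. Alternatively, we use a spare flag of $s$ as the coin, since a flag equal to $1$ discloses the record. The plan is to look ahead in the run of $\mathcal A$ to find later tokens, and to spend a flag only when this fails.

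Let $\nu=4L^2$. A *bank* consists of $3\nu$ spare flags of every large session. Reserve disjoint banks $\beta_{a,i}$ and $\beta'_{a,i}$ for $1\le a\le L$ and $1\le i\le\nu$, and say that they have *height* $a$. Reserve one more bank $\beta_*$ of height $L+1$. This takes $3\nu(2\nu L+1)\le100L^5$ flags per session.

We define a procedure $\mathrm{Sim}_a(\sigma,\ell,\beta)$, where $\sigma$ is a state of $\mathcal A$, $\ell\le2^a$, and $\beta$ is a bank of height greater than $a$. It runs $\mathcal A$ for $\ell$ steps from $\sigma$ with fresh private coins, and returns the trajectory. It handles a probe $(s,t)$ as follows.

1. If $a\ge1$, it performs $\nu$ *look-aheads* from the current state, each covering all the remaining steps of this call. Look-ahead $i$ runs the first half of these steps by $\mathrm{Sim}_{a-1}$ with bank $\beta_{a,i}$. It then runs the second half by $\mathrm{Sim}_{a-1}$ with bank $\beta'_{a,i}$.
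2. If some look-ahead contains the probe $(s,t+3)$, the procedure has the later tokens and answers with a private coin.
3. Otherwise, it answers with the first flag of $s$ in $\beta$ that this call has not yet used. If none is left, an *overflow* occurs.

The look-aheads are then discarded. The sampler runs $\mathrm{Sim}_L$ for $M$ steps from the initial state with bank $\beta_*$, and halts at the first overflow. For the analysis, we instead let the procedure answer an overflowing probe with a private coin and free access to the backup bits. It suffices to show that this version is exact and rarely overflows.

**Claim 1.** *Fix $\sigma$ and all flags outside $\beta$. The trajectory returned by $\mathrm{Sim}_a(\sigma,\ell,\beta)$ has the law of $\ell$ steps of $\mathcal A$ from $\sigma$.*

*Proof.* The look-aheads use only banks of height at most $a$, so they do not depend on $\beta$. Each probe is decided by a fresh coin or by an unused flag of $\beta$. Either one succeeds with probability $2q$ given the past. ∎

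In particular, the trajectory is independent of all banks of height at most $a$. This is why those banks can be used again at every step.

**Claim 2.** *Fix $\sigma$ and let all banks be random. The call $\mathrm{Sim}_a(\sigma,\ell,\beta)$ itself, not counting its subcalls, overflows with probability at most $2M2^{-\nu}$.*

*Proof.* A call with $a=0$ makes at most one probe and cannot overflow, so let $a\ge1$. Call a probe $(s,t)$ *risky* if a true run of $\mathcal A$ from the current state, over the remaining steps, avoids the probe $(s,t+3)$ with probability at least $1/2$.

Consider any step. By Claim 1, the current state is independent of the banks of height at most $a$. Condition on this state and on the banks of height below $a$. The $\nu$ look-aheads then use disjoint banks and coins, so they are independent. Each has the law of a true run, by two applications of Claim 1. A probe that is not risky therefore spends a flag with probability at most $2^{-\nu}$. Summing over the steps gives $M2^{-\nu}$.

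The trajectory of the call also has the law of a true run. After a risky probe of $s$, with conditional probability at least $1/2$ there are at most two further probes of $s$. Apply this to the risky probes of $s$ numbered $1,4,7,\dots$. Given that $s$ has a first risky probe, it has more than $3\nu$ of them with probability at most $2^{-\nu}$. A union bound over the step of that first probe gives another $M2^{-\nu}$.

Outside these events, no session spends more than $3\nu$ flags. ∎

Let $\epsilon_a$ be the supremum over $\sigma$ and $\ell$ of the probability that an overflow occurs anywhere inside $\mathrm{Sim}_a$, with all banks random. A call makes at most $2\nu M$ direct subcalls.

The starting state of each subcall is independent of the banks that the subcall uses. For a first half, this follows from Claim 1 for the calling procedure. For a second half, it follows in addition from Claim 1 for the first half, whose output is independent of $\beta'_{a,i}$ and of the lower banks. Hence

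$$\epsilon_0=0,\qquad\epsilon_a\le2M2^{-\nu}+2\nu M\,\epsilon_{a-1}.$$

Since $2\nu\le2^L$ for $L\ge10$, we obtain

$$\epsilon_L\le2^{-\nu}(2\nu M)^L\le2^{-4L^2}\,2^{2L^2}=2^{-2L^2}.$$

Finally, each step makes at most one query of its own. The query counts thus satisfy $Q_0\le1$ and $Q_a\le M(1+2\nu Q_{a-1})$, so that $Q_L\le(3\nu M)^L\le2^{3L^2}$. ∎
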